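\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}

\title{\bf The one-sided Heisenberg chain: Uniqueness, symmetry and
spontaneous magnetization under power-law memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the chain with complete connections in which a unit vector of
$\mathbb{R}^N$ is drawn, at inverse temperature $\beta$, in the field
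$\sum_{k\ge1}k^{-\alpha}S_{t-k}$ created by its own past. We prove:
(i) Uniqueness for $\alpha>3/2$, and rotation invariance of all consistent
chains for $\alpha\ge 3/2$. (ii) Spontaneous magnetization at low temperature,
hence a continuum of ergodic chains, for every $N\ge3$ and every $\alpha$ in an
interval $(\alpha_0,3/2)$. The critical decay exponent is therefore $3/2$, and
the square-summability threshold of Johansson and \"Oberg is attained by a
ferromagnetic pair interaction with pure power-law couplings.
\end{abstract}

\section{Introduction}

Fern\'andez and Maillard (2005) built for chains with complete connections a
theory parallel to that of Gibbs measures, with the study of phase transitions
as one of its motivations. On the side of uniqueness the parallel is by now well
developed. On the side of coexistence it is not. The basic one-dimensional
Gibbsian transitions occur in ferromagnets with couplings $k^{-\alpha}$,
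$1<\alpha<2$ (Dyson, 1969; Kunz and Pfister, 1976; Fr\"ohlich, Israel, Lieb and
Simon, 1978). The published transitions for stationary, continuous and non-null
kernels occur instead in models designed for the purpose, by means of majority
rules or of scales chosen recursively (Bramson and Kalikow, 1993; Hulse, 2006;
Dias and Friedli, 2016; Berger, Hoffman and Sidoravicius, 2018). This paper
proves a phase transition for the chain version of a standard power-law
ferromagnet, the classical $O(N)$ model.

We obtain two types of results. The first ones exclude symmetry breaking for
$\alpha\ge3/2$. They are short adaptations of known arguments: the
square-summability criterion of Johansson and \"Oberg (2003), and the entropy
proof of the Mermin--Wagner theorem (Fr\"ohlich and Pfister, 1981). The second,
and main, result says that for $N\ge3$, for $\alpha$ slightly below $3/2$ and at
low temperature, \emph{every} ergodic chain is magnetized. We expect the same
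for all $1<\alpha<3/2$ and for $N=2$, but we do not prove it.

Several earlier works are close to ours. Hammond and Sheffield (2013) found the
threshold $3/2$ for a linear two-letter chain which copies a letter from its
past. Their kernel is not non-null, and the constant configurations are
consistent with it for every exponent. Fern\'andez and Maillard (2007)
transferred Dyson's transition to chains on a half line, whose kernels are not
stationary. Johansson, \"Oberg and Pollicott (2019) proved a transition for the
one-sided Dyson potential, which is not a transition probability. In the physics
literature, Ding and Cai (2026) computed, for a planar rotor with power-law
memory, a spin-wave spectrum proportional to $|\omega|^{2-2\alpha}$. This is
integrable at the origin precisely for $\alpha<3/2$. To our knowledge, no phase
transition had been proven for a stationary non-null kernel given by a pair
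interaction with couplings $k^{-\alpha}$.

Reflection positivity is not available for chains, and we know of no useful
correlation inequality. Our proof is a multiscale induction of the type
introduced by Fr\"ohlich and Spencer (1983). Its main new ingredient exploits the
\emph{unbroken} part of the symmetry. The fluctuations around the local
magnetization can be turned about that axis by independent random rotations, at
bounded entropy cost, provided the slow part of the path is corrected by solving
a linear fractional equation. This produces square-root cancellations without any
mixing estimate. The other difficulty is that a rare accident can leave the chain
pointing opposite to its past, in unstable equilibrium. We show that this is the
only way of not recovering, by means of a Lyapunov functional of the kind used for
Volterra equations (Levin, 1963) and an inequality of \L ojasiewicz type. A second
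change of measure, along the unstable mode, shows that such episodes are short.

\section{Preliminaries}

The alphabet $E$ is the unit sphere of $\mathbb{R}^N$, $N\ge2$, with uniform
probability $ds$, and $(S_t)$ are the coordinates on $\Omega=E^{\mathbb{Z}}$. We
use the following notation.
\begin{itemize}
\item Intervals are sets of integers, though their endpoints may be real. For a
sequence $z$, $z_I=|I|^{-1}\sum_{s\in I}z_s$. The $\sigma$-algebra generated by
$(S_s)_{s\le t}$ is $\cF_{\le t}$.
\item For $e\in E$, $P_e$ is the orthogonal projection onto $e^\perp$. The
\emph{direction} of $v\neq0$ is $v/|v|$.
\item For $\alpha>1$ we put $J_k=k^{-\alpha}$,
$H_t^{>k}=\sum_{j>k}J_jS_{t-j}$ and $H_t=H_t^{>0}$.
\end{itemize}

\begin{defi}[One-sided $O(N)$ model]
The model at inverse temperature $\beta>0$ is the left interval-specification $f$
whose singletons are
\[
f_t(ds\mid S_{<t})=p(s\mid H_t)\,ds,\qquad
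p(s\mid h)=e^{\beta s\cdot h-\Phi(h)},\qquad
\Phi(h)=\log\int e^{\beta s\cdot h}\,ds .
\]
We denote by $\cG(f)$ the set of \emph{consistent chains}, that is, of
probability measures under which $f_t$ is the law of $S_t$ given $\cF_{\le t-1}$
for every $t$. We write $\PP$ for the law of the process run from a fixed past.
All estimates on $\PP$ are uniform in that past.
\end{defi}

The kernels are stationary and continuous, and their densities are bounded above
and below. By compactness and Ces\`aro averaging, $\cG(f)$ contains a stationary
chain. We need three facts from Section 3 of Fern\'andez and Maillard (2005). A
chain is extreme in $\cG(f)$ if and only if it is trivial on the tail
$\bigcap_t\cF_{\le t}$. Conditioning on a tail event preserves consistency. The
extreme stationary chains are the ergodic ones.

\section{Results on uniqueness and symmetry}

\begin{theo}[Fast decay]\label{th:fast}
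Let $N\ge2$ and $\beta>0$.
\begin{enumerate}[\rm(a)]
\item If $\alpha>3/2$, there is exactly one consistent chain.
\item If $\alpha\ge3/2$, every consistent chain is invariant under $SO(N)$.
\end{enumerate}
\end{theo}

\section{Results on the phase transition}

\begin{theo}[Spontaneous magnetization]\label{th:main}
There is an absolute constant $\alpha_0<3/2$ with the following property. Let
$\alpha_0<\alpha<3/2$, $N\ge3$ and $0<\eps<1$. Then for all $\beta$ large enough:
\begin{enumerate}[\rm(a)]
\item There is a sequence $n_j\to\infty$ such that, for every $\mu\in\cG(f)$,
\[
\liminf_{j\to\infty}\Bigl|\frac1{n_j}\sum_{k=1}^{n_j}S_{-k}\Bigr|\ge1-\eps
\qquad\mu\text{-a.s.}
\]
\item Every ergodic $\mu\in\cG(f)$ satisfies $|\mu(S_0)|\ge1-\eps$, and every
$e\in E$ is the direction of $\mu(S_0)$ for some ergodic $\mu\in\cG(f)$.
\end{enumerate}
\end{theo}

\begin{coro}[Critical exponent]
For every $N\ge3$, the supremum of the exponents $\alpha$ for which
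$|\cG(f)|>1$ at some temperature equals $3/2$.
\end{coro}

\begin{rema}
The spin at lag $k$ changes $\log p$ by $O(\beta k^{-\alpha})$. Hence the one-sided
Dobrushin criterion of Fern\'andez and Maillard (2005) gives uniqueness at small
$\beta$ for every $\alpha>1$, and Theorem \ref{th:main} describes a transition in
the temperature. The variations of $\log p$ are $O(n^{1-\alpha})$, so the exponent
$1/2$ in the square-summability criterion cannot be lowered within this family.
\end{rema}

\begin{rema}
The value of $\alpha_0$ given by the proof is very close to $3/2$. The restriction
ensures that an accident of size $L$ is repaired on a scale only slightly larger
than $L$, so that one accident at a time has to be considered. We leave open the
cases $\alpha\le\alpha_0$ and $N=2$, and uniqueness at $\alpha=3/2$.
\end{rema}

\section{Proofs on uniqueness and symmetry}

Fix the past up to time $0$. Let $O_t\in SO(N)$ be $\cF_{\le t-1}$-measurable,
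with $O_t=\mathrm{Id}$ for $t\le0$. We define the transformed path and the
\emph{mismatch} by
\[
S'_t=O_tS_t,\qquad M_t=\sum_{k\ge1}J_k(O_{t-k}-O_t)S_{t-k}.
\]
The field of $S'$ at time $t$ is $O_tH_t+M_t$.

\begin{lemm}[Change of measure]\label{l:girs}
Let $r>1$, let $\mathcal A$ be an event determined by the path up to a bounded
stopping time $\tau$, and let $\mathcal A'$ be its image under $S\mapsto S'$.
Suppose that $B\sum_{0<t\le\tau}|M_t|^2\le1$ on $\mathcal A$. Here either
$B=\beta^2$, or else $B=\beta\ge4r^2$ and $|H_t|\ge1$ on $\mathcal A$ for
$0<t\le\tau$. Then, with $C$ depending only on $r$ and $N$,
\[
\PP(\mathcal A')\le C\,\PP(\mathcal A)^{1-1/r},\qquad
\PP(\mathcal A)\le C\,\PP(\mathcal A')^{1-1/r}.
\]
\end{lemm}

\begin{proof}
The map $S\mapsto S'$ is a triangular bijection preserving the product of the
uniform measures. So $\PP(\mathcal A')=\EE[\mathbf 1_{\mathcal A}Y]$, where
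$Y=\prod_{0<t\le\tau}p(S_t\mid H_t+v_t)/p(S_t\mid H_t)$ and $v_t=O_t^{-1}M_t$.
Given $\cF_{\le t-1}$, the $\lambda$-th power of the $t$-th factor has expectation
\[
\exp\bigl\{\Phi(H_t+\lambda v_t)-\Phi(H_t)-\lambda[\Phi(H_t+v_t)-\Phi(H_t)]\bigr\}.
\]
The Hessian of $\Phi$ at $h$ is $\beta^2$ times the covariance of
$p(\cdot\mid h)$. It is at most $\beta^2$ and at most $C\beta/|h|$. On $\mathcal A$
the expectation above is therefore at most $\exp(C_\lambda B|M_t|^2)$ for
$|\lambda|\le r$. Dividing $Y^\lambda$ by the product of these expectations gives a
martingale of mean one. Hence $\EE[\mathbf 1_{\mathcal A}Y^\lambda]\le C_\lambda$.
Apply H\"older's inequality with $\lambda=r$ and with $\lambda=1-r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:fast}]
(a) Two pasts create at time $t>0$ fields that differ by $O(t^{1-\alpha})$, which
is square summable. The preceding computation shows that the two laws satisfy
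$\PP(\mathcal A)\le C\,\PP'(\mathcal A)^{1/2}$ for every cylinder $\mathcal A$ of the
future. So $\mu(\mathcal A)\le C\mu'(\mathcal A)^{1/2}$ for all
$\mu,\mu'\in\cG(f)$ and all cylinders, hence for all events. Taking for $\mu'$ the
measure $\mu$ conditioned on a tail event, we see that $\mu$ is tail trivial. Thus
every point of the convex set $\cG(f)$ is extreme, and it is a singleton.

(b) Fix an antisymmetric matrix $X$, integers $1\le l<n$, and the past up to time
$-n$. For $-n\le t\le0$ put $O_t=\exp(\Delta_tX)$ with
$\Delta_t=\log(n/(l\vee|t|))/\log(n/l)$. Then
\[
|M_t|\le\frac{C}{\log(n/l)}\sum_kk^{-3/2}\log\Bigl(1+\frac k{l\vee|t|}\Bigr)
\le\frac{C\,(l\vee|t|)^{-1/2}}{\log(n/l)} .
\]
The relative entropy of the law of $S'$ with respect to that of $S$, up to time
$0$, is $\EE[-\log Y]\le\beta^2\sum_t\EE|M_t|^2$. This tends to zero as
$n\to\infty$. Since $S'=e^XS$ on $[-l,0]$, the marginal of any consistent chain on
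$[-l,0]$ is invariant under $e^X$. The same applies to every interval.
\end{proof}

\section{Proofs for the linearized dynamics}

From now on $N\ge3$, and we write
\[
a=\alpha-1=\tfrac12-\eta,\quad\gamma=0.9,\quad\chi=0.99\eta,\quad
\chi'=0.998\eta,\quad\theta=\tfrac12+0.999\eta,\quad\nu=\kappa/4 .
\]
First $\kappa>0$ is chosen small, then $\eta>0$ small compared with $\kappa$, and
finally $\beta$ large. Multiplicative constants $c,C$ may depend on $\alpha$ and
$N$. \emph{Constants that occur in exponents do not.}

Let $\|g\|$ be the supremum norm of a sequence and
$[g]_\rho=\sup_{s\ne t}|g_t-g_s|/|t-s|^\rho$. For bounded sequences $g,z$ whose
values can be multiplied (scalars, vectors or matrices) we put
\[
\cL_zg(t)=\sum_{k\ge1}J_k(g_t-g_{t-k})z_{t-k}.
\]

\begin{lemm}\label{l:op}
Let $a<\rho<1$ and $L\ge1$, and let $\bar z$ be an average of delays of $z$ by at
most $i\ge0$ steps. Then
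\begin{gather*}
\|\cL_zg\|\le C\|z\|\bigl(\|g\|+L^\rho[g]_\rho\bigr)L^{-a},\qquad
[\cL_zg]_{\rho-a}\le C\|z\|[g]_\rho,\\
\|\cL_zg-\cL_{\bar z}g\|\le C\|z\|[g]_\rho\,i^{\rho-a}.
\end{gather*}
\end{lemm}

\begin{proof}
For the first bound, split the sum at $k=L$. For the others let
$F(t,s)=J_{t-s}(g_t-g_s)\mathbf 1_{s<t}$, and move $t$ or $s$ by $h$. The terms with
$t-s\le3h$ contribute at most $C[g]_\rho h^{\rho-a}$. A term with $t-s=k>3h$ changes
by at most $C[g]_\rho(h^\rho k^{-1-a}+hk^{\rho-2-a})$, and these changes have a sum
of the same order.
\end{proof}

\begin{lemm}\label{l:inv}
There is $\eps_1>0$ such that the following holds with $\Lambda=\eps_1^{-3}$. Let
$w$ be scalar, with $|w|\le1$ everywhere and $w\ge1-\eps_1$ on $(-\Lambda T,T)$. If
$g$ vanishes for $t\le0$, then $\cL_wb=g$ has on $(-\infty,T]$ a unique solution
$b=\cL_w^{-1}g$ vanishing for $t\le0$. Moreover:
\begin{enumerate}[\rm(a)]
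\item $\cL_w^{-1}$ has a nonnegative kernel, and $\|b\|\le CT^a\|g\|$.
\item $[b]_\rho\le C[g]_{\rho-a}$ for $\rho\in\{0.6,\gamma\}$.
\item If $t_0\ge0$, $L\ge1$ and
$|g_t|\le L^{-a}(1+\frac{t-t_0}L)^{-1}\mathbf 1_{t>t_0}$, then
$|b_t|\le C(1+\frac{t-t_0}L)^{-\theta}\mathbf 1_{t>t_0}$.
\end{enumerate}
\end{lemm}

\begin{proof}
For $0\le t_0<t\le T$ we have
\begin{equation}\label{e:kill}
\sum_{s\le t_0}J_{t-s}w_s\ge(1-C\eps_1)(t-t_0)^{-a}/a .
\end{equation}
The equation is thus a recursion for $b_t$ with nonnegative coefficients. Comparison
with $\mathbf 1_{t>0}$ gives (a).

(b) If $w\equiv1$, then $b=q*g$, where $q$ is a multiple of the renewal sequence of
$J/\sum J$. The renewal sequence of a log-convex distribution is log-convex (de
Bruijn and Erd\H os, 1953). Being bounded, $q$ is nonincreasing and convex. The
identity $\sum_{k\le n}q_k\sum_{j>n-k}J_j=1$ now gives $q_n\le Cn^{a-1}$, and
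convexity gives $q_n-q_{n+1}\le Cn^{a-2}$. With $q_n=0$ for $n<0$,
\[
b_t-b_{t-h}=\sum_{s\le t}(q_{t-s}-q_{t-h-s})(g_s-g_t),
\]
and splitting at $t-s=2h$ proves (b). In general, $\cL_1b=g+\cL_{1-w}b$. The part
of the last term coming from times $s>-\Lambda T$ has $[\,\cdot\,]_{\rho-a}$ at most
$C\eps_1[b]_\rho$, by Lemma \ref{l:op}. The other part is $b_tV_t$, with
$|V_t|\le C(\Lambda T)^{-a}$ and $|V_{t+1}-V_t|\le C(\Lambda T)^{-1-a}$ for $t\ge0$.
It obeys the same bound. Both parts are absorbed if $\eps_1$ is small.

(c) At the cost of a constant we may assume $L$ large. Let
$B_t=(1+\frac{t-t_0}L)^{-\theta}\mathbf 1_{t>t_0}$ and $r=t-t_0+L$. By
\eqref{e:kill} and convergence of Riemann sums, for $t>t_0$,
\[
\cL_wB(t)\ge r^{-a}B_t\Bigl[\frac{1-C\eps_1}a
-\int_0^1\frac{(1-v)^{-\theta}-1}{v^{1+a}}\,dv-o(1)\Bigr]\qquad(L\to\infty).
\]
The integral increases with $\theta$ and would equal $1/a$ at $\theta=1-a$. Since
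$\theta<1-a$, the bracket is positive for small $\eps_1$. As $a+\theta<1$, we get
$\cL_wB\ge c|g|$, and (a) concludes.
\end{proof}

\begin{lemm}[Interior regularity]\label{l:reg}
Let $x$ be scalar with $|x|\le1$, let $y$ be bounded, and let $d\ge L\ge1$. Assume
that on $(t-d,t]$ we have $x\ge1-\eps_1$ and $|y|\le A$, and that there
\[
u=y/x,\qquad g_s=\sum_kJ_k(x_{s-k}u_s-y_{s-k})
\]
satisfy $|g_s|\le\sigma L^{-a}$ and $|g_s-g_{s-1}|\le\sigma L^{-1-a}$. Assume also
that $|\sum_Iy|\le Ah(h/d)^\gamma$ for all $h\ge d$ and all intervals
$I\subset(t-h,t]$. Then
\[
|u_t-u_{t-h}|\le C\bigl(A(h/d)^\gamma+\sigma(h/L)^{0.6}\bigr),\qquad0\le h<d .
\]
\end{lemm}

\begin{proof}
Let $T=d/(\Lambda+1)$. We may assume $T$ large and $h\le T/2$. Let $\varphi$ rise
linearly from $0$ at $t-T$ to $1$ at $t-T/2$, and be constant elsewhere. Then
\[
\cL_x(\varphi u)=\varphi g+\cL_{y\mathbf 1_{(t-d,t]}}\varphi+\varphi G,\qquad
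G_s=\sum_{s'\le t-d}J_{s-s'}y_{s'} .
\]
Summation by parts gives $|G_s-G_{s-1}|\le CAd^{-1-a}$ on $(t-T,t]$. By Lemmas
\ref{l:op} and \ref{l:inv},
\[
\varphi u=b^1+b^2+G_t\,\cL_x^{-1}\varphi,\qquad
[b^1]_{0.6}\le C\sigma L^{-0.6},\quad[b^2]_\gamma\le CAd^{-\gamma},\quad
[\cL_x^{-1}\varphi]_\gamma\le Cd^{a-\gamma}.
\]
Comparison with the function rising linearly from $0$ at $t-T/2$ to $1$ at $t$ shows
that $\cL_x^{-1}\varphi(t)\ge cd^a$. Evaluating at $t$, we obtain
$|G_t|\le Cd^{-a}(A+\sigma(d/L)^{0.6})$, and the claim follows.
\end{proof}

\section{Proofs on the change of scale}

\subsection{Good times}

\begin{defi}
A time $t$ is \emph{$(L,\de,\eps)$-good} if there is $e\in E$ such that, for all
intervals $I\subset[t-2L,t)$,
\begin{enumerate}[(G1)]
\item $e\cdot S_I\ge1-\eps$ whenever $|I|\ge L\de^4$;
\item $|P_eS_I|\le\de(L/|I|)^\nu$;
\item $|P_eH_t^{>L}|\le\de L^{-a}$.
\end{enumerate}
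We call $L$ the \emph{level}, and we fix a measurable choice $e_t$ of the
\emph{axis} $e$.
\end{defi}

Goodness is preserved if $\de$ or $\eps$ is increased. We always assume that $L$ is
a power of two, $\eps\le\eps_1/10$, $\de\le\beta^{-0.4}$ and
\begin{equation}\label{e:adm}
B\,L^{2\eta}\de^{2.9}\le1 .
\end{equation}
Here $B=\beta^2$. We also allow $B=\beta$, in which case the hypotheses of this
section include $|H_s|\ge1$ at all the times assumed good. The letter $K$ denotes a
power of two in $[\de^{-\kappa},\de^{-3\kappa}]$.

We write $\lesssim$ for an inequality up to a factor $C(\log1/\de)^C$, and $O_*$ for
a bound up to a factor $K^C$, with $C$ independent of $\kappa$. An event is
\emph{overwhelming} if, for each $M$, its complement has probability $O(\de^M)$.
Since $L\le\de^{-2/\eta}$, we may intersect such events over all the times and levels
we consider. We shall use the smoothed path
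\[
Z_t=L^{-2}\sum_{i,j=0}^{L-1}S_{t-1-i-j}.
\]
The smoothed path of a higher level is an average of delays of this one.

\begin{lemm}\label{l:good}
Suppose all times in $(t-20L,t]$ are good, and let $P=P_{e_t}$. Then for
$s\in(t-10L,t]$:
\begin{enumerate}[\rm(i)]
\item $|e_s-e_t|\lesssim\de$, $|PZ_s|\lesssim\de$ and $e_s\cdot Z_s\ge1-\eps$.
\item $|PH_s^{>k}|\lesssim\de L^\nu(k+1)^{-a-\nu}$ for $0\le k\le5L$.
\item $W=Z\wedge\cL_1Z$ satisfies $|W_t|\lesssim\de L^{-a}$ and
$|W_t-W_{t-1}|\lesssim\de L^{-1-a}$.
\end{enumerate}
\end{lemm}

\begin{proof}
The windows of two good times at distance at most $L$ share an interval $I$ of length
$L$, and both axes are within $C\de$ of the direction of $S_I$. This gives (i). For
(ii), cut $H_s^{>k}-H_s^{>L}$ into dyadic ranges, sum by parts, and use (G2) and (G3).
For (iii), let $\tilde S_s=S_{[s-L,s)}$. For $k\le L$ we have
$|\tilde S_s-\tilde S_{s-k}|\le2k/L$ and
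$|P(\tilde S_s-\tilde S_{s-k})|\lesssim\de(k/L)^{1-\nu}$. With (ii) this yields, on
$[t-L,t]$,
\[
|P\tilde S|\lesssim\de,\qquad|\cL_1\tilde S|\lesssim L^{-a},\qquad
|P\cL_1\tilde S|\lesssim\de L^{-a}.
\]
Now $Z_t=\tilde S_{(t-L,t]}$ obeys the same bounds, and
$Z_t-Z_{t-1}=(\tilde S_t-\tilde S_{t-L})/L$ obeys them with a factor $1/L$. Each term
of the wedge product contains a transverse factor.
\end{proof}

\subsection{Random rotations about the axis}

We say that the path is \emph{$(d,A)$-flat} at $t$ if, for some $e\in E$, we have
$e\cdot Z\ge1-\eps_1$ and $|P_eZ|\le A$ on $(t-d,t]$, and
$|\sum_IP_eS|\le Ah(h/d)^\gamma$ for all $h\ge d$ and all intervals
$I\subset(t-h,t]$.

\begin{prop}\label{p:step}
Let $m=K^5L$. With overwhelming probability the following holds for all $d\ge Km$ and
$A$ such that $A(m/d)^\gamma\le\de$. If all times in $(t-2d,t]$ are
$(L,\de,\eps)$-good and the path is $(d,A)$-flat at $t$, then $t$ is
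$(KL,\de K^{-\chi'},\eps+\de^{1/2})$-good.
\end{prop}

\begin{proof}
\emph{1st stage: the amplitude on the scale $m$.} Let $t=m$. We apply Lemma
\ref{l:reg} to the components $x,y$ of $Z$ along and across the axis of flatness.
There $g=(x\cL_1y-y\cL_1x)/x$, so Lemma \ref{l:good}(iii) allows $\sigma\lesssim\de$.
For $m\le h<d$, the direction of $Z$ thus varies by $\lesssim\de K^3(h/m)^\gamma$ over
the last $h$ steps. For $h\ge d$ we use flatness itself. The hypotheses therefore
imply the following event $\mathcal H$, in which $e=e_0$: all times in
$(-2\Lambda m,m]$ are good, their axes are within $\lesssim\de K^3$ of $e$, and
\begin{equation}\label{e:amp}
\Bigl|\sum_IP_eS\Bigr|\lesssim\de K^3h(h/m)^\gamma\qquad(h\ge m,\ I\subset[m-h,m)).
\end{equation}
We condition on $\cF_{\le0}$, which fixes $e$, and from now on we use only
$\mathcal H$.

Let $r=\lceil L\de^4\rceil$, and write $\bar S_s=S_{(s-r,s]}=x_se+y_s$ with
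$y_s\perp e$. The delays involved are at most $L\de^4$. On $(-\Lambda m,m)$ we have
$x\ge1-\eps_1/2$, and $|y|\lesssim\de K^3$ because $\de^{-4\nu}\le K$. On $[0,m]$, the
field $\sum_{s\le-\Lambda m}J_{t-s}y_s$ is $\lesssim\de K^3L^{-a}$ by (G3), and its
increments are $\lesssim\de K^3m^{-1-a}$ by \eqref{e:amp}.

A sequence $\psi$ of operators on $e^\perp$ will be called \emph{slow} if it is
constant for $s\le0$, bounded by $C$, and has increments at most $C/L$. We define
\[
b^\psi=-\cL_x^{-1}\cL_y\psi,\qquad\Pi[\psi]=\psi y+x\,b^\psi .
\]
The map $\Pi$ is linear and $\Pi[\mathrm{Id}]=y$. By Lemmas \ref{l:op} and
\ref{l:inv} and the bounds just listed,
\begin{equation}\label{e:b}
\|b^\psi\|+L^\gamma[b^\psi]_\gamma=O_*(\de).
\end{equation}

\emph{2nd stage: localized pieces.} Let $\psi$ be slow and supported in
$(s_0,s_0+2L)$, $0\le s_0<m$. We claim that $\Pi[\psi]$ vanishes up to $s_0$ and that,
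for $s<m$ and $I\subset(-\infty,m)$ with $|I|\ge L$,
\begin{equation}\label{e:piece}
|\Pi[\psi]_s|\lesssim\de K\Bigl(\frac L{L+|s-s_0|}\Bigr)^\theta,\qquad
|\Pi[\psi]_I|\lesssim\de\Bigl(\frac L{|I|+\mathrm{dist}(s_0,I)}\Bigr)^\theta .
\end{equation}
Choose $u_0\perp e$ with $e+u_0$ parallel to $e_{s_0}$, and let $z=y-xu_0$. This is a
bounded linear function of $P_{e_{s_0}}\bar S$. Since
$\cL_{xu_0}\psi=\cL_x(\psi u_0)$, we have $\Pi[\psi]=\psi z-x\cL_x^{-1}\cL_z\psi$. By
(G2), $|\psi z|\lesssim\de K$ and the sums of $\psi z$ over intervals are
$\lesssim\de L$. Hence $|\cL_z\psi(t)|\lesssim\de L(t-s_0)^{-1-a}$ for $t>s_0+4L$. For
smaller $t$, Lemma \ref{l:good}(ii) gives
\[
|\cL_z\psi(t)|=\Bigl|\sum_{k\ge0}(\psi_{t-k}-\psi_{t-k-1})\sum_{j>k}J_jz_{t-j}\Bigr|
\lesssim\de L^{-a}.
\]
Lemma \ref{l:inv}(c) now proves \eqref{e:piece}.

\emph{3rd stage: the transformation.} Let $U_0=\mathrm{Id}$, and let $U_1,U_2,\dots$
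be Haar distributed in $SO(e^\perp)$, independent of each other and of $S$. Put
$R_s=\mathrm{Id}$ for $s\le0$ and
\[
R_s=U_i\exp\bigl((s/L-i)\log(U_i^{-1}U_{i+1})\bigr),\qquad iL\le s\le(i+1)L .
\]
Then $R$ is slow, and $R_s$ is Haar distributed for $s\ge L$. Since $N\ge3$, the mean
$\zeta_s$ of $R_s^{-1}$ vanishes for $s\ge L$. We extend $R_s$ by $R_se=e$, and put
\[
b=b^R,\qquad O_s=\exp(X_{b_s})R_s,\qquad\text{where }X_bv=(e\cdot v)b-(b\cdot v)e .
\]
Given $U$, the rotation $O_s$ is $\cF_{\le s-1}$-measurable. (Outside $\mathcal H$, set
$b_s=0$ whenever the recursion defining it is singular.) On $\mathcal H$,
\[
O_t\bar S_s=x_se+R_ty_s+x_sb_t-(R_t^{-1}b_t\cdot y_s)e+Q_t\bar S_s,\qquad
\|Q\|+L^\gamma[Q]_\gamma=O_*(\de^2).
\]
As $\cL_yR+\cL_xb=0$, we get $\cL_{\bar S}O=O_*(\de^2L^{-a})$. The mismatch is
$M=-\cL_SO$. By Lemma \ref{l:op}, replacing $S$ by $\bar S$ costs
$\lesssim\de^{4(\gamma-a)}L^{-a}\le\de^{1.6}L^{-a}$. So $|M|\le\de^{3/2}L^{-a}$, and by
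\eqref{e:adm},
\begin{equation}\label{e:cost}
B\sum_{0<s<m}|M_s|^2\le BL^{2\eta}K^5\de^3\le1\qquad\text{on }\mathcal H .
\end{equation}

Primes denote the objects built from $S'=OS$. Since $O$ varies by $O(\de^3)$ over
$r-1$ steps,
\[
x'=x+O_*(\de^2),\qquad y'=Ry+xb+O_*(\de^2).
\]
Expanding the definitions and using $\cL_yR+\cL_xb=0$ gives the identity
\[
\cL_x(\psi b)+\cL_y(\psi R)=\cL_{Ry+xb}\,\psi .
\]
For slow $\psi$ it follows that
$\cL_{x'}(b^{\psi R}-\psi b)=-\cL_{y'}\psi+O_*(\de^2L^{-a})$. By Lemma \ref{l:inv}(a),
$b'^{\,\psi}=b^{\psi R}-\psi b+O_*(\de^2)$, and therefore
\begin{equation}\label{e:group}
\Pi'[\psi]=\Pi[\psi R]+O_*(\de^2).
\end{equation}
In particular $\Pi'$ also satisfies \eqref{e:piece}, and
$y=\Pi'[R^{-1}]+O_*(\de^2)$.

\emph{4th stage: cancellations.} Consider first a \emph{fixed} path $S'$ for which
$x'\ge1-\eps_1$ on $(-\Lambda m,m)$ and $\Pi'$ satisfies \eqref{e:piece}. With
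$\varphi_i(s)=(1-|s/L-i|)_+$ we have
\[
\Xi:=\Pi'[R^{-1}]-\Pi'[\zeta]=\sum_{i\ge0}\Pi'[\varphi_i(R^{-1}-\zeta)].
\]
The $i$-th term has mean zero and depends only on $U_{i-1},U_i,U_{i+1}$. As
$\theta>1/2$, the squares of the bounds \eqref{e:piece} have sums over $i$ that are
$\lesssim\de^2K^2$ and $\lesssim\de^2(L/|I|)^{2\theta-1}$. We apply Hoeffding's
inequality to each residue class of $i$ modulo $3$, with a deviation factor
$\log^2(1/\de)$. With overwhelming probability in $U$,
\begin{equation}\label{e:khin}
\|\Xi\|\lesssim\de K,\qquad|\Xi_I|\lesssim\de(L/|I|)^{\theta-1/2}\quad
\text{for }L\le|I|\le m .
\end{equation}
Let $\mathcal B_U$ be the set of paths of this kind for which \eqref{e:khin} fails. By
Fubini's theorem, the mean over $U$ of $\PP(\mathcal B_U)$ is $O(\de^M)$ for all $M$. By
\eqref{e:cost} and Lemma \ref{l:girs},
$\PP(\mathcal H,\ OS\in\mathcal B_U)\le C\,\PP(\mathcal B_U)^{1/2}$ for each $U$.

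Hence, with overwhelming probability, if $\mathcal H$ holds then there is a value of
$U$ for which \eqref{e:khin} holds with $S'=OS$. Fix it, and let $\hat y=\Pi'[\zeta]$.
By \eqref{e:group}, the sequence $y-\hat y$ satisfies the bounds \eqref{e:khin}. It
vanishes for $s\le0$.

\emph{5th stage: the new axis.} Let $v=b'^{\,\zeta}$. For $s\ge L$ we have
$\hat y_s=x'_sv_s$ and
\begin{equation}\label{e:harm}
\sum_kJ_k(x'_{s-k}v_s-\hat y_{s-k})=0 .
\end{equation}
This includes $s=m$ if we put $x'_m=1$ and $\hat y_m=v_m$. By \eqref{e:amp},
\eqref{e:khin} and \eqref{e:harm}, Lemma \ref{l:reg} applies to $(x',\hat y)$ with
$d=m/2$, $\sigma=0$ and $A\lesssim\de K^3$. Thus
\begin{equation}\label{e:v}
|v_m-v_{m-k}|\lesssim\de K^{-0.6}\bigl(k/(KL)\bigr)^\gamma,\qquad k\le2KL .
\end{equation}
Let $e^*$ be the direction of $e+v_m$. Then $P_{e^*}\bar S=P_{e^*}(y-xv_m)$, and
\[
y-xv_m=(y-\hat y)+(\hat y-x'v_m)+O_*(\de^3).
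\]
For $I\subset[m-2KL,m)$ with $|I|\ge L$ we have $|S_I-\bar S_I|\le2\de^4$, so
\eqref{e:khin} and \eqref{e:v} give $|P_{e^*}S_I|\lesssim\de(L/|I|)^{\theta-1/2}$. In
particular the old axes in this window are within $\lesssim\de$ of $e^*$. Therefore
$|P_{e^*}S_I|\lesssim\de(L/|I|)^\nu$ if $|I|<L$. Since $\chi'<\theta-1/2<\nu$, this
proves the new (G2). The new (G1) follows from the old one by subdividing $I$.

Finally, by \eqref{e:harm}, the sum of $J_k(\hat y-x'v_m)_{m-k}$ over $k>KL$ is minus
the sum over $k\le KL$, which is $\lesssim\de K^{-0.6}(KL)^{-a}$ by \eqref{e:v}. The sum
of $J_k(y-\hat y)_{m-k}$ over $k>KL$ is $\lesssim\de K^{1/2-\theta}(KL)^{-a}$ by
\eqref{e:khin} and summation by parts. Replacing $\bar S$ by $S$ costs
$O(\de^4(KL)^{-a})$. This proves the new (G3).
\end{proof}

\subsection{The energy}

For $k\ge1$ let $n_t$ be the direction of $G_k(t)=\sum_{j\ge k}J_jZ_{t-j}$, and put
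\[
\mathcal E_k(t)=\sum_{j\ge k}J_j(|Z_{t-j}|-n_t\cdot Z_{t-j}),\qquad
\Gamma_k(t)=\sum_{j\ge k}(J_j-J_{j+1})(|Z_{t-j}|-n_t\cdot Z_{t-j}).
\]
The vector $n_t$ minimizes the first sum over the sphere. So $\mathcal E_k$ is
nonincreasing in $k$, and using $n_t$ at time $t+1$ gives
\begin{equation}\label{e:energy}
\mathcal E_k(t+1)\le\mathcal E_k(t)-\Gamma_k(t)+J_k(|Z_{t+1-k}|-n_t\cdot Z_{t+1-k}).
\end{equation}
The terms with $j\ge j_0$ contribute at most $Cj_0^{-a}$ to $\mathcal E_k$. Choosing
$j_0$ so that this is about $\mathcal E_k/2$, we find
\begin{equation}\label{e:diss}
\Gamma_k\ge c\,\mathcal E_k^{1+1/a}.
\end{equation}

\begin{lemm}\label{l:bal}
Suppose all times in $(t-200k,t]$ are good, with the same $\de$, at each of the levels
$L,KL,\dots,k$. Let $Z$ be the smoothed path of level $L$. Then $|G_k(t)|\ge ck^{-a}$,
and for $s\in[t-k,t]$ the direction of $Z_s$ is within $\lesssim\de K$ of $n_t$.
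\end{lemm}

\begin{proof}
By (G2), the axes of a given time at consecutive levels differ by at most $C\de K^\nu$.
So on $(t-150k,t]$ the direction of $Z$ is within $\lesssim\de K$ of the level-$k$ axis
$e$ of $t$. The lags in $[k,100k]$ then outweigh the larger ones, and
$e\cdot G_k(t)\ge ck^{-a}$. By Lemma \ref{l:good}(ii) at level $k$,
$|P_eG_k(t)|\lesssim\de k^{-a}$.
\end{proof}

\begin{coro}\label{c:climb}
The following statements hold with overwhelming probability.
\begin{enumerate}[\rm(a)]
\item If all times in $(t-L\de^{-1.15},t]$ are $(L,\de,\eps)$-good, then $t$ is
$(KL,\de K^{-\chi'},\eps+\de^{1/2})$-good.
\item Let $\hat L$ be a power of two with $L\de^{-\kappa}\le\hat L\le\de^{-500/\eta}$,
and let $\hat\de=\de(L/\hat L)^{\chi'}$. If all times in $(t-\hat L\hat\de^{-2},t]$ are
$(L,\de,\eps)$-good, then $t$ is $(\hat L,\hat\de,\eps+\de^{1/3})$-good.
\end{enumerate}
\end{coro}

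\begin{proof}
(a) Take $k=L$. By Lemma \ref{l:bal}, the last term of \eqref{e:energy} is at most
$\iota\lesssim\de^2K^2L^{-1-a}$. By \eqref{e:diss}, after $n$ steps we have
$\mathcal E_L\le C(n^{-a}+\iota^{a/(1+a)})$. So
$\mathcal E_L\le C(L\de^{-1.15})^{-a}$ on the second half of the interval. Let
$d=L\de^{-1.12}$. For $s\in(t-d,t]$, the average of $|Z|-n_s\cdot Z$ over
$(t-3d,t-2d]$ is then $O(\de^{0.03a})$. All these $n_s$, and with them the directions
of the $Z_s$, are therefore close to a single vector. The path is $(d,1)$-flat at $t$,
and $(m/d)^\gamma=K^{4.5}\de^{1.008}\le\de$. Proposition \ref{p:step} applies.

(b) Iterate (a), with the least possible $K$ until the remaining ratio is itself an
allowed value of $K$. Condition \eqref{e:adm} persists because $2.9\chi'>2\eta$, and the
number of steps is bounded in terms of $\alpha$.
\end{proof}

\section{Proofs on the phase transition}

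\subsection{Relaxation after an accident}

In this subsection and the next, $B=\beta^2$, $K$ is the least power of two above
$\de^{-\kappa}$, and $L\le D\le T$, where \eqref{e:adm} holds with $T$ in place of $L$.
We say that the past is \emph{aligned} with $e$ if
\begin{equation}\label{e:aligned}
e\cdot Z_s\ge1-\eps_1/2\quad\text{and}\quad|P_eZ_s|\le\de K^2\qquad
\text{for }-T\de^{-4}<s\le-D .
\end{equation}
Nothing is assumed about the times in $(-D,0]$, where the accident takes place.

\begin{prop}\label{p:relax}
There are an absolute constant $C_1$ and a constant $C_2\ge2$, depending only on
$\kappa$, such that the following holds with overwhelming probability. Suppose the past
is aligned with $e$ and all times in $(0,T]$ are $(L,\de,\eps)$-good. Then for some
$t_*$ we have $|P_eZ|\le\de K^{C_1}$ on the two, possibly empty, intervals
\[
[D\de^{-C_2},\,t_*\de^{C_2}]\qquad\text{and}\qquad[t_*\de^{-C_2},\,T\de^{C_2}],
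\]
with $e\cdot Z<0$ on the first and $e\cdot Z>0$ on the second.
\end{prop}

\begin{proof}
Suppose that $|P_eZ|\le A$ on $[t_1,t_2]\subset[D,T]$, where $A=1$ or
$\de K^3\le A\le\de^{0.01}$. We shall prove the conclusion with $t_1,t_2$ in place of
$D,T$, an absolute constant in place of $C_2$, and the bound
\begin{equation}\label{e:round}
A'=\de K^C(A/\de)^{23/24},\qquad C\text{ absolute}.
\end{equation}
This suffices. Indeed, we start with $A=1$ and repeat the step on each of the two
intervals. On each of them $e\cdot Z$ has constant sign, so later steps only trim the
ends. After $n$ steps, where $(23/24)^n\le\kappa$, the bound is at most
$\de K^{24C+1}$.

\emph{1st stage: choice of the level.} Let $t_1\de^{-3}\le t\le t_2$. Put
$Q=(A/\de)^{1.15}K^9$, and let $k=k(t)$ be the largest number $K^jL$ not exceeding
$Kt/Q$. We claim that all times in $(t/4,t]$ are good, with the same $\de$, at the
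levels $L,KL,\dots,k$. If $A=1$ this follows from Corollary \ref{c:climb}(a). Otherwise
the path is $(t/K,CA)$-flat at the times of $(t/8,t]$, at each of these levels, with
axis $e$ or $-e$. To see this, note that the times in $(-D,t_1]$ contribute at most
$2t\de^3$ to the sums, and that the condition on the sums is void for
$h\ge T\de^{-4}$. So Proposition \ref{p:step} applies at each level. In both cases each
of the boundedly many steps shortens the good interval by at most $2t/K$.

For the purpose of computing $n_t$ and $\mathcal E_k$, we replace $Z_s$ by
$(e\cdot Z_s)e$ on the range of \eqref{e:aligned}, and by $e$ for the other $s\le0$.
This changes $G_k(t)$ by $O(\de K^2t^{-a})$. By Lemma \ref{l:bal}, $n_t$ stays within
$\lesssim\de K^2$ of the direction of $Z_s$ for $s\in[t-k,t]$. Inequality
\eqref{e:energy} holds for any sequence $Z$, and its last term is at most
\[
\omega^2t^{-1-a},\qquad\omega^2:=\de^2K^6Q^{3/2}\le\de^{1/4}.
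\]

\emph{2nd stage: an almost monotone quantity.} Let
$h(t)=\sum_{s\le0}J_{t-s}|Z_s|$, and let $\mathcal E^+$, $\Gamma^+$ be the parts of
$\mathcal E_k(t)$, $\Gamma_k(t)$ with $k\le j<t$. Define
\[
F(t)=\frac{\mathcal E_{k(t)}(t)}{h(t)}=\frac{\mathcal E^+}{h(t)}+1-n_t\cdot e,\qquad
\mathcal D(t)=t^{1+a}\Gamma^+ .
\]
Since $k(t)$ is nondecreasing, \eqref{e:energy} gives
\[
h(t+1)\bigl(F(t+1)-F(t)\bigr)\le
\mathcal E^+\Bigl(1-\frac{h(t+1)}{h(t)}\Bigr)-\Gamma^++\omega^2t^{-1-a}.
\]
Here $1-h(t+1)/h(t)\le J_t/h(t)\le0.6/t$, while $\Gamma^+\ge1.4\,\mathcal E^+/t$. Hence,
with absolute constants,
\begin{equation}\label{e:mono}
F(t+1)-F(t)\le\bigl(-c\,\mathcal D(t)+C\omega^2\bigr)/t .
\end{equation}
Next, $P_{n_t}G_k(t)=0$ and $|P_nZ|^2\le2(|Z|-n\cdot Z)$. By the Cauchy--Schwarz
inequality,
\[
h(t)|P_{n_t}e|\le\sum_{k\le j<t}J_j|P_{n_t}Z_{t-j}|
\le C\,t^{(1-a)/2}(\Gamma^+)^{1/2}.
\]
Therefore, again with absolute constants,
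\begin{equation}\label{e:loj}
|P_en_t|^2+|F(t)-1+n_t\cdot e|+\mathrm{dist}\bigl(F(t),\{0,2\}\bigr)
\le C\,\mathcal D(t).
\end{equation}

\emph{3rd stage: consequences.} Initially $F\le CQ^a\le\de^{-1}$. Let $t_*$ be the first
time at which $F<1$, or $t_2$ if there is none. By \eqref{e:mono} and \eqref{e:loj},
wherever $F$ is farther than $C\omega^2$ from $\{0,2\}$, it decreases at a rate at least
$c\,\mathrm{dist}(F,\{0,2\})$ in the variable $\log t$. It follows that
\[
F(t)\le C\bigl(\omega^2+(t_*/t)^c\bigr)\ \text{ after }t_*,\qquad
|F(t)-2|\le C\bigl(\omega^2+\de^{-1}(t_1\de^{-3}/t)^c+(t/t_*)^c\bigr)\
\text{ before }t_* .
\]
Let $t$ lie in one of the two intervals of the statement. If the trimming exponent is
large enough, $F$ is within $C\omega^2$ of $2$, respectively of $0$, on $[t/2,t+1]$. By
\eqref{e:mono}, the average of $\mathcal D$ over $(t/2,t]$ is $O(\omega^2)$. By
\eqref{e:loj}, so is that of $|P_en_s|^2$.

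By Lemma \ref{l:bal}, the directions of $Z_s$ and $Z_t$ differ by
$\lesssim\de K(1+Q(t-s)/t)$ for $s\in(t/2,t]$. If $\xi=|P_eZ_t|\ge\de K^3$, then
$|P_en_s|\ge\xi/2$ on a fraction $\gtrsim\min(1,\xi/(\de KQ))$ of this interval. So
$\xi^2\min(1,\xi/(\de KQ))\lesssim\omega^2$, whence $\xi\le\de K^4Q^{5/6}$. This is
\eqref{e:round}. Since $A'$ is small and the direction of $Z$ moves by $\lesssim\de$ at
each step, $e\cdot Z$ has constant sign on each interval. The sign is read from
\eqref{e:loj} at a time where $\mathcal D=O(\omega^2)$.
\end{proof}

We now fix $\kappa\le10^{-5}/C_1$. In particular $\de K^{C_1}\le\de^{0.999}$.

\subsection{Instability of the reversed state}

\begin{prop}\label{p:unst}
Let $\de=L^{-\chi}$, $\beta^2\le L^{0.01\eta}$ and $D\le t_1\le t_2\le L^{1.02}\le T$.
Fix a past up to time $0$ that is aligned with $e$, and put
\[
\mathcal N(t)=\bigl\{e\cdot Z_s\le-1+\eps_1/2\ \text{ and }\ |P_eZ_s|\le\de^{0.999}\
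\text{ for all }t_1<s\le t\bigr\}.
\]
Then $\PP(\mathcal N(t_2))\le\de^{-7}(t_1/t_2)^{1.44}$.
\end{prop}

\begin{proof}
Let $t_0\ge t_1\de^{-4}$ and $\hat t=t_0\de^{-0.27}\le t_2$. It suffices to show that
$\PP(\mathcal N(\hat t)\mid\cF_{\le t_0})\le\de^{0.39}$ on $\mathcal N(t_0)$, and to
iterate, because $0.39/0.27>1.44$. Write $Z=xe+y$ with $y\perp e$.

\emph{1st stage: the unstable mode.} Let $w_s=1$ for $s\le t_1$ and
$w_s=\max(-x_s,1-\eps_1)$ for $s>t_1$. For $t_0\le t\le\hat t$ put
\[
V_t=\sum_{s\le t_1}J_{t-s}(1+x_s),\qquad
\sigma_t=t_0^{-a}\min\Bigl(1,\frac{t-t_0}{t_0}\Bigr)^{\gamma-a}\frac{t_0}t .
\]
By \eqref{e:aligned}, $(2-\eps_1)t^{-a}/a\le V_t\le Ct^{-a}$. Also
$|V_{t+1}-V_t|\le Ct^{-1-a}$. Let $\phi$ vanish up to $t_0$ and solve
$\cL_w\phi-V\phi=\sigma$. This is a recursion with nonnegative coefficients, and
$\phi_t$ is $\cF_{\le t-1}$-measurable.

The increasing function $g_t=((t-t_0)_+/t_0)^\gamma$ satisfies
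$\cL_wg\le\cL_1g\le C(t-t_0)^{-a}g_t$. Moreover, as $t-t_0\to\infty$,
\[
\frac{(t-t_0)^a\,\cL_1g(t)}{g_t}\longrightarrow
\frac1a+\int_0^1\frac{1-(1-v)^\gamma}{v^{1+a}}\,dv .
\]
At $a=1/2$ the integral is less than $\int_0^1v^{-1/2}dv=1/a$. So for small $\eta$ and
$\eps_1$ we have $\cL_wg\le Vg$ for $t\ge Ct_0$, and $\cL_wg\le C\sigma$ before. Hence
$\phi\ge cg$. The first time $\tau$ at which $\phi\ge\de^{-0.24}$ is therefore at most
$\hat t$.

On any half line $(-\infty,t]$ with $t\le\hat t$, Lemma \ref{l:inv}(b) and interpolation
give
\[
[\phi]_\gamma\le Ct_0^{-a}[\phi]_\gamma^{1-a/\gamma}\|\phi\|^{a/\gamma}
+Ct_0^{-\gamma}(\|\phi\|+1),\qquad\text{so}\qquad
[\phi]_\gamma\le Ct_0^{-\gamma}(\|\phi\|+1).
\]
In particular $0\le\phi\le2\de^{-0.24}$ up to $\tau$. All this holds for every
continuation of the path.

\emph{2nd stage: shifting along the mode.} For $v\perp e$ with $|v|\le\de^{1.04}$, let
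$O_t=\exp(X_{\phi_tv})$ for $t\le\tau$, with $X$ as in the proof of Proposition
\ref{p:step}. The angles are at most $2\de^{0.8}$. Since $L\le t_0\de^4$, the smoothed
path of $S'=OS$ is
\begin{equation}\label{e:shift}
Z'_s=O_sZ_s+O(\de^4),\qquad s\le\tau .
\end{equation}
Let $\mathcal A_v$ be the event that $S'$ satisfies $\mathcal N(\tau)$. On
$\mathcal A_v$, \eqref{e:shift} shows that $w=-x$ and $|y|\le C\de^{0.8}$ on
$(t_1,\tau]$. Thus $\cL_x\phi=-(\cL_w\phi-V\phi)=-\sigma$. The transverse field created
at $t\ge t_0$ by the times $s\le t_1$ is $O(\de K^2t_0^{-a})$. Expanding $O_tZ_s$ to
first order, and using Lemma \ref{l:op} to pass from $S$ to $Z$, we get
\[
|M_t|\le\de^{1.04}\sigma_t+C\de^{1.6}t_0^{-a},\qquad
\beta^2\sum_{t\le\tau}|M_t|^2\le C\beta^2t_0^{2\eta}\de^{2.08}
\le CL^{(2.05-2.0592)\eta}\le1 .
\]
The image of $\mathcal A_v$ contains $\mathcal N(\hat t)$. By Lemma \ref{l:girs},
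\[
\PP(\mathcal N(\hat t)\mid\cF_{\le t_0})\le
C\,\PP(\mathcal A_v\mid\cF_{\le t_0})^{0.99}.
\]
By \eqref{e:shift}, $P_eZ'_\tau=y_\tau+x_\tau\phi_\tau v+O(\de^{1.6})$, and $\phi$ and
$\tau$ do not depend on $v$. So $\mathcal A_v$ and $\mathcal A_{v'}$ are disjoint if
$|v-v'|\ge10\de^{1.239}$. As $\dim e^\perp\ge2$, we can choose at least $c\de^{-0.398}$
vectors with this spacing. One of the corresponding events has conditional probability
at most $C\de^{0.398}$, which proves the claim.
\end{proof}

\subsection{The induction}

Let $C_0=2C_2+15$. For $\de=L^{-\chi}$ we consider the following statement.
\begin{quote}
$\mathbf H(L,\eps)$: for every past up to time $0$ and every $t\ge L\de^{-C_0}$, the
probability that all times in $[t,t+L]$ are $(L,\de,\eps)$-good is at least
$1-L^{-1/20}$.
\end{quote}

\begin{lemm}[First scale]\label{l:base}
Let $L_0$ be the least power of two above $\beta^{200/\eta}$. Then
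$\mathbf H(L_0,\beta^{-0.1})$ holds for large $\beta$.
\end{lemm}

\begin{proof}
Under $p(\cdot\mid h)$, the expectation of $\exp(\beta(|h|-s\cdot h)/2)$ is bounded
uniformly in $h$ and $\beta$. So with probability $1-O(\beta^{-M})$, for all $M$, we have
\[
|H_s|-S_s\cdot H_s\le\beta^{-0.99},\qquad\text{hence}\qquad
|S_s\wedge H_s|\le C\beta^{-0.495},
\]
throughout $(t-L_0^{1+\chi C_0},t+L_0]$.

Let $\mathcal E(s)=\sum_kJ_k(1-S_s\cdot S_{s-k})$. From
$S_{s+1}\cdot H_{s+1}\ge S_s\cdot H_{s+1}-\beta^{-0.99}$ we obtain, as in
\eqref{e:energy} and \eqref{e:diss},
\[
\mathcal E(s+1)\le\mathcal E(s)-c\,\mathcal E(s)^{1+1/a}+\beta^{-0.99}.
\]
After $\beta$ steps, $\mathcal E\le C\beta^{-0.66a}$. Then $|H_s|\ge1$. As in Corollary
\ref{c:climb}(a), the spins of any interval of length $d=\beta^{0.6}$ are close to a
single vector. Lemma \ref{l:reg}, applied to $S$ with $L=A=1$ and
$\sigma=C\beta^{-0.495}$, gives $|S_s-S_{s-1}|\le C\beta^{-0.495}$.

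So after $2\beta$ steps every time $s$ is $(1,\beta^{-0.49},\beta^{-0.49})$-good, with
axis $S_{s-1}$. Condition \eqref{e:adm} holds with $B=\beta$. We conclude by Corollary
\ref{c:climb}(b) with $\hat L=L_0$.
\end{proof}

\begin{lemm}[Inductive step]\label{l:ind}
Let $\beta$ be large, $L\ge L_0$ and $\eps\le\eps_1/20$. Let $L'$ be the least power of
two above $L^{1.02}$. Then $\mathbf H(L,\eps)$ implies
$\mathbf H(L',\eps+L^{-\chi/4})$.
\end{lemm}

\begin{proof}
Let $\de=L^{-\chi}$. The exponents $C$ below depend only on $\kappa$. We can therefore
take $\eta$ so small that every factor $\de^{-C}$ is at most $L^{10^{-4}}$. This is where
$\alpha$ must be close to $3/2$. Let $L_1$ be the least power of two above $L^{1.016}$,
and put
\[
\de_1=\de(L/L_1)^{\chi'}\ge\de^{1.02},\qquad D=3L\de^{-C_0},\qquad
T=L'\de^{-2C_2-5}.
\]
Fix $t$ as in $\mathbf H(L',\cdot)$. We cut the window $[t-T\de^{-8},t+2T]$ into at most
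$L^{0.02}\de^{-C}$ blocks of length $L$. A block is \emph{bad} if it contains a time that
is not $(L,\de,\eps)$-good. We work on the intersection of the overwhelming events used
below.

\emph{1st stage: there is at most one accident.} Applying $\mathbf H(L,\eps)$ twice, two
bad blocks at distance at least $L\de^{-C_0}$ occur with probability at most
\begin{equation}\label{e:two}
L^{0.04-0.1}\de^{-C}.
\end{equation}
We discard this event. If no bad block meets $[t-L'\de^{-3},t+L']$, Corollary
\ref{c:climb}(b) gives the conclusion, because $\chi'>\chi$. Otherwise, define $t_0$ so
that the first bad block begins just after $t_0-D$. All bad times of the window lie in
$(t_0-D,t_0]$, and $t-L'\de^{-3}\le t_0\le t+L'+D$.

Let $\hat T$ be the least power of two above $2T\de^{-5}$. By Corollary
\ref{c:climb}(b), the $\hat T$ times preceding the accident are good at a sequence of
levels that goes from $L$ to $\hat T$ through $L_1$. Let $e$ be the axis of $t_0-D$ at
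level $\hat T$, and let $Z^1$ be the smoothed path of level $L_1$. We compare the axes of
consecutive levels as in Lemma \ref{l:bal}. This shows that the inequalities in
\eqref{e:aligned} hold at all these times, both for $(Z,\de)$ and for $(Z^1,\de_1)$.

\emph{2nd stage: the chain returns to $e$.} We apply Proposition \ref{p:relax} with
origin $t_0$. If $t_*\de^{C_2}\ge L_1$, then $\mathcal N(L_1)$ occurs, with
$t_1=D\de^{-C_2}$. For a given position of the first bad block, its badness, the vector
$e$ and the alignment are all determined by $\cF_{\le t_0}$. By Proposition
\ref{p:unst}, this case has total probability at most
\begin{equation}\label{e:one}
L^{0.02-0.05-1.44\times0.016}\de^{-C}\le L^{-0.053}\de^{-C}.
\end{equation}
We discard it as well. Then $e\cdot Z_s>0$ for
$L_1\de^{-2C_2}\le s-t_0\le T\de^{C_2}$.

By Corollary \ref{c:climb}(b), the times of the window after $t_0+L_1\de^{-2C_2}$ are
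$(L_1,\de_1,\eps+\de^{1/3})$-good. We apply Proposition \ref{p:relax} again, with this
origin and with $(L_1,\de_1,2L_1\de^{-2C_2})$ in place of $(L,\de,D)$. Since $Z^1$ is an
average of delays of $Z$, we have $e\cdot Z^1>0$ at the left end of the first interval.
That interval is therefore empty, and the second one contains
$[t_0+L_1\de^{-6C_2},t+L']$.

Let $D_2=L_1\de^{-7C_2}$. We have shown that every interval
$I\subset(t_0-T\de^{-5},t+L']$ satisfies
\begin{equation}\label{e:abs}
|P_eS_I|\lesssim\de_1^{1-C_1\kappa}+\frac{D_2}{|I|},\qquad
e\cdot S_I\ge1-\eps-2\de^{1/3}-\frac{D_2}{|I|}.
\end{equation}

\emph{3rd stage: the accident is absorbed.} Let $\de_2=\de_1\de^{-2C_1\kappa}$, and let
$L_2$ be the least power of two above $D_2\de^{-4/\nu}$. All times in
$[t-L'\de^{-3},t+L']$ are $(L_2,\de_2,\eps+3\de^{1/3})$-good with axis $e$. Indeed, (G1)
follows from \eqref{e:abs}. So does (G2) when $|I|\ge D_2\de^{-2}$, and for shorter $I$
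its right-hand side exceeds $1$. Finally, (G3) follows from \eqref{e:abs} by summation
by parts, the times before $t_0-T\de^{-5}$ contributing $O(\de^2L_2^{-a})$.

By Corollary \ref{c:climb}(b), all times in $[t,t+L']$ are good at level $L'$, with third
parameter $\eps+\de^{1/4}$ and second parameter
\[
\de_2(L_2/L')^{\chi'}
=(L')^{-\chi}\,(L/L')^{\chi'-\chi}\,\de^{-2C_1\kappa}\,(L_2/L_1)^{\chi'}
\le(L')^{-\chi}\,\de^{1.6\times10^{-4}-2C_1\kappa-C\eta}\le(L')^{-\chi}.
\]
The probabilities \eqref{e:two} and \eqref{e:one}, together with those of the complements
of the overwhelming events, add up to at most $L^{-0.052}\le(L')^{-1/20}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We may assume $\eps\le\eps_1/20$. Let $n_0=L_0$, and let $n_{j+1}$ be the least power of
two above $n_j^{1.02}$. For large $\beta$ we have
$\beta^{-0.1}+\sum_jn_j^{-\chi/4}\le\eps$. Lemmas \ref{l:base} and \ref{l:ind} then give
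$\mathbf H(n_j,\eps)$ for all $j$.

(a) These bounds are uniform in the past. So for $\mu\in\cG(f)$, the time $0$ fails to be
good at level $n_j$ with $\mu$-probability at most $n_j^{-1/20}$. The claim follows from
(G1) and the Borel--Cantelli lemma.

(b) If $\mu$ is ergodic, the averages in (a) converge to $\mu(S_0)$, so
$|\mu(S_0)|\ge1-\eps$. The stationary consistent chains form a nonempty compact convex
set. It has an extreme point, which is ergodic. The images of this chain under $SO(N)$
are ergodic and consistent, and their magnetizations point in all directions.
\end{proof}

\end{document}
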